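\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\vA}{\boldsymbol{A}}
\newcommand{\vB}{\boldsymbol{B}}
\newcommand{\vE}{\boldsymbol{E}}
\newcommand{\vF}{\boldsymbol{F}}
\newcommand{\vW}{\boldsymbol{W}}
\newcommand{\vj}{\boldsymbol{j}}
\newcommand{\vr}{\boldsymbol{\rho}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Derivation of the non-abelian Vlasov--Maxwell (hard loop) equations from lattice quantum chromodynamics with many flavours}
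\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Kogut--Susskind Hamiltonian with gauge group $SU(N_c)$ and $N$ flavours of Wilson quarks. We prove that, in a joint continuum, weak coupling and many-flavour limit, its real-time dynamics converges to the hard loop equations, the non-abelian Vlasov--Maxwell system of the quark--gluon plasma. The gauge field is quantized, the Dirac sea is present, Gauss's law may be imposed exactly, and the limiting equations are not regularized. The convergence holds for large data on every bounded time interval, with an error of the order of the lattice spacing, provided that $N$ exceeds a fixed power of the inverse lattice spacing. We also prove that the hard loop equations have global smooth solutions.
\end{abstract}

\section{Introduction}

The hard loop equations play for the quark--gluon plasma the role that the Vlasov--Maxwell system plays for an ordinary plasma. Let $G=SU(N_c)$ with $N_c\ge2$, let $\mathfrak g$ be the space of traceless Hermitian $N_c\times N_c$ matrices, and let $\mathbb T=\mathbb R^3/\mathbb Z^3$. The unknowns are $\mathfrak g^3$-valued: a gauge potential $\vA(t,x)$, an electric field $\vE(t,x)$, and a function $\vW(t,x,v)$, $|v|\le2$, which describes the colour polarization of the particles with velocity $v$. With
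\[
D_j=\partial_j-i[\vA_j,\cdot\,],\qquad \vF_{ij}=\partial_i\vA_j-\partial_j\vA_i-i[\vA_i,\vA_j]=\textstyle\sum_k\epsilon_{ijk}\vB_k,
\]
the equations read, in the temporal gauge,
\begin{equation}\label{HL}
\begin{cases}
\partial_t\vA=-\vE,\\
\partial_t\vE=D\times\vB-\vj,\qquad \vj=\int v\,\big(\vW\cdot d\mu(v)\big),\\
(\partial_t+v\cdot D)\vW=\vE+v\times\vB .
\end{cases}
\end{equation}
The initial data obey Gauss's law
\begin{equation}\label{Gauss}
D\cdot\vE=\vr:=\int\vW\cdot d\mu(v).
\end{equation}
The medium enters through a finite $\mathbb R^3$-valued measure $\mu$ on $\{|v|\le2\}$ with
\begin{equation}\label{adm}
\int d\mu(v)=0,\qquad\int v\times d\mu(v)=0 .
\end{equation}
If $d\mu=m_D^2\,v\,d\Omega(v)/4\pi$ on the unit sphere, then $w=v\cdot\vW$ solves $(\partial_t+v\cdot D)w=v\cdot\vE$. In this case \eqref{HL} is the system of Blaizot and Iancu \cite{BI93,BI02}, which generates the hard thermal loops of Braaten and Pisarski \cite{BP}. Other measures describe anisotropic, possibly unstable, plasmas \cite{MRS}.

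The derivations of \eqref{HL} in these works are formal. For an abelian gauge field, Leopold and Saffirio \cite{LS} obtained a regularized Vlasov--Maxwell system from the Maxwell--Schr\"odinger equations, as a step towards deducing plasma kinetics from quantum field theory, and Leopold \cite{L} reached the same system from the Pauli--Fierz Hamiltonian. Here we derive \eqref{HL} from a non-abelian quantum gauge theory with many flavours.

\subsection{Heuristic discussion}\label{sec:model}

We first define the model, and then explain the scaling.

Let $\eps^{-1}\in\mathbb N$ and $\mathbb L=(\eps\mathbb Z/\mathbb Z)^3$. A gauge configuration $U=(U_j(x))$ is a point of $\mathcal U=G^{3|\mathbb L|}$. On the one-quark space $\mathfrak h=\ell^2(\mathbb L;\mathbb C^4\otimes\mathbb C^{N_c})$ it defines the unitary shifts
\[
(\tau_j\varphi)(x)=U_j(x)\varphi(x+\eps e_j),\qquad \tau^m=\tau_1^{m_1}\tau_2^{m_2}\tau_3^{m_3}\quad(m\in\mathbb Z^3),
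\]
and the plaquette variables $U_{ij}=\tau_i\tau_j\tau_i^*\tau_j^*$, which are multiplication operators. A smooth matrix-valued symbol $\Phi(x,p)=\sum_m\Phi_m(x)e^{im\cdot p}$, with $p\in\mathbb T^*=\mathbb R^3/2\pi\mathbb Z^3$, is quantized by
\[
\Op_U(\Phi)=\sum_m\Phi_m\tau^m .
\]
The Wilson--Dirac operator is $h_U=\Op_U(h)$, where
\[
h(p)=\sum_{j=1}^3\alpha_j\sin p_j+\alpha_0\Big(m_q+\sum_{j=1}^3(1-\cos p_j)\Big)=\lambda(p)\big(P_+(p)-P_-(p)\big).
\]
Here $\alpha_0,\dots,\alpha_3$ are anticommuting Dirac matrices and $m_q>0$. The function $\lambda\ge m_q$ and the rank-two projections $P_\pm$ are smooth, and the velocity $v(p)=\nabla\lambda(p)$ satisfies $|v(p)|\le\sqrt3$.

The Hilbert space is $\mathcal H=L^2(\mathcal U)\otimes\mathcal F$, where $\mathcal F$ is the fermionic Fock space over $\mathfrak h\otimes\mathbb C^N$. Choose a basis of $\mathfrak g$ with $\tr(t^at^b)=\delta^{ab}$. Let $L^a_j(x)$ be $-i$ times the derivative along $U_j(x)\mapsto e^{ist^a}U_j(x)$. The Kogut--Susskind Hamiltonian \cite{KS} is
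\begin{equation}\label{H}
H=\frac{g^2}2\sum_{x,j,a}L_j^a(x)^2+\frac1{2g^2}\sum_{x,\,i<j}|U_{ij}(x)-1|^2+d\Gamma(h_U\otimes1),
\end{equation}
with $|\cdot|$ the Frobenius norm. It is a bounded smooth perturbation of a Laplacian on a compact manifold. Hence it is self-adjoint, and its dynamics preserves smooth vectors. A gauge transformation $q:\mathbb L\to G$ acts on $U$ by $\tau_j\mapsto q\tau_jq^*$, and on $\mathcal H$ by $(R(q)\psi)(U)=\Gamma(q)\psi(q^{-1}\cdot U)$. A state is called \emph{physical} if it is fixed by every $R(q)$. This is the quantum form of Gauss's law.

We fix $\kappa>0$ and consider
\begin{equation}\label{Schr}
i\eps\partial_t\psi_t=H\psi_t,\qquad g^2N=\kappa\eps^2 .
\end{equation}
The second relation makes the plasma frequency of order one. The rescaled fields and the flavour-averaged quark density matrix are defined by
\[
\hat E=\frac\kappa N\sum_aL^at^a,\qquad B_{ij}=\frac{i}{\eps^2}(U_{ij}-1),\qquad \Tr(X\hat\gamma)=\frac1Nd\Gamma(X\otimes1)\quad\text{for all $X$ on $\mathfrak h$}.
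\]
In the notation of Section~\ref{sec:not},
\begin{equation}\label{H2}
H=N\Big[\frac1{2\kappa\eps}\big(\|\hat E\|^2+\|B\|^2\big)+\Tr(h_U\hat\gamma)\Big].
\end{equation}
The commutators of $U$, $\hat E$ and $\hat\gamma$ are of order $1/N$. The associated classical phase space $\mathcal P$ consists of the triples $y=(U,E,\gamma)$ with $U\in\mathcal U$, $E\in\mathfrak g^{3|\mathbb L|}$ and $\gamma$ self-adjoint on $\mathfrak h$. Gauge transformations act on $E$ and $\gamma$ by conjugation. For a $\mathfrak g$-valued link field $X$, let $\delta_X$ be the derivative along $\dot U=i\eps XU$. Then $\delta_XB=-\mathcal C_UX$, with the covariant curl
\begin{equation}\label{curl}
\eps(\mathcal C_UX)_{ij}=(X_i+\tau_iX_j\tau_i^*)U_{ij}-U_{ij}(X_j+\tau_jX_i\tau_j^*).
\end{equation}
Computing $\frac i\eps[H,\cdot\,]$ from \eqref{H2} gives
\begin{equation}\label{MF}
\dot U=i\eps EU,\qquad i\eps\dot\gamma=[h_U,\gamma],\qquad\langle X,\dot E\rangle=\langle\mathcal C_UX,B\rangle-\kappa\eps\Tr(\gamma\,\delta_Xh_U)\quad\text{for all }X .
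\end{equation}
These are the exact Heisenberg equations if the product $EU$ is symmetrized. We write $\mathcal V$ for the gauge equivariant vector field that they define on $\mathcal P$.

Now suppose that the quarks are close to a homogeneous colourless state
\[
n(p)=n_+(p)P_+(p)+n_-(p)P_-(p).
\]
The Dirac vacuum corresponds to $n_+=0$, $n_-=1$. If $U\approx e^{-i\eps\vA}$, the quark momenta change by $O(\eps)$ in unit time, so one expects $\gamma\approx\Op_U(n+\eps u)$. The coupling in \eqref{Schr} is tuned so that the small correction $\eps u$ carries a current of order one. Expanding \eqref{MF} in $\eps$ leads to \eqref{HL}, with
\begin{equation}\label{u}
u(t,x,p)=-\sum_{s=\pm}\big(\vW(t,x,sv(p))\cdot\nabla n_s(p)\big)P_s(p)
\end{equation}
and with $\mu$ given by
\begin{equation}\label{mu}
\int f\cdot d\mu=-2\kappa\sum_{s=\pm}\int_{\mathbb T^*}f(sv(p))\cdot\nabla n_s(p)\,\frac{dp}{(2\pi)^3}.
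\end{equation}
This measure satisfies \eqref{adm}, by integration by parts.

\subsection{Notation}\label{sec:not}

For matrix-valued lattice fields, $\langle X,Y\rangle=\eps^3\sum\operatorname{Re}\tr(X^*Y)$, summed over sites and direction indices, and $\norm X$ is the associated norm. Continuum fields are restricted to $\mathbb L$ without comment. For operators on $\mathfrak h$ we put $\norm X_{\HS}^2=\eps^3\Tr X^*X$, so that $\norm{\Op_U(\Phi)}_{\HS}\le\sum_m\norm{\Phi_m}$. The orthogonal projection of a matrix onto $\mathfrak g$ is denoted by $\Pi$. The colour density is $\rho(x)=\kappa\eps^{-1}\Pi\tr_{\mathbb C^4}\gamma(x,x)$, and $\langle y\rangle=(1+|y|^2)^{1/2}$.

Constants $C$ may depend on $N_c,\kappa,m_q,n_\pm$, the time $T$ and the solution of \eqref{HL}, but never on $\eps$ or $N$. We write $a\lesssim b$ for $a\le Cb$. We write $a\preceq b$ for $a\le C\eps^{-k}b$ with a universal exponent $k$.

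\subsection{Organisation of the paper}

Section~\ref{sec:main} states the results and relates them to earlier work. Section~\ref{sec:prel} contains estimates on joint measurements and on parallel transport. Theorem~\ref{thm} and Corollary~\ref{cor} are proved in Section~\ref{sec:proof}, Proposition~\ref{prop:states} in Section~\ref{sec:states}, and Proposition~\ref{prop:gwp} in Section~\ref{sec:gwp}. Appendix~\ref{app} recovers the Blaizot--Iancu equations with the usual Debye mass.

\section{Main results}\label{sec:main}

\begin{assumption}\label{ass}
The occupation numbers $n_\pm:\mathbb T^*\to[0,1]$ are smooth.
\end{assumption}

\begin{remark}
Fermi--Dirac distributions at any positive temperature and any chemical potential are allowed. No isotropy or stability condition is needed.
\end{remark}

The limiting system is globally well posed.

\begin{proposition}\label{prop:gwp}
Let $\mu$ satisfy \eqref{adm}. For all smooth initial data satisfying \eqref{Gauss}, system \eqref{HL} has a unique smooth solution on $[0,\infty)$, and \eqref{Gauss} holds at all times.
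\end{proposition}

A physical state is spread over whole gauge orbits, so it can be compared with a classical solution only modulo gauge transformations. To do this we measure all variables simultaneously and approximately.

Regard $\mathcal P$ as a submanifold of $\mathbb R^d$, $d\lesssim\eps^{-6}$, by using real orthonormal coordinates $y_1,\dots,y_d$ for the matrix entries of $U$, $E$ and $\gamma$. Let $\hat y_1,\dots,\hat y_d$ be the corresponding self-adjoint operators. Fix once and for all a real $\theta_0\in C_c^\infty((-1,1))$ with $\norm{\theta_0}_{L^2}=1$. Put $\sigma=N^{-1/3}$, $\theta(\xi)=\prod_i\sigma^{1/2}\theta_0(\sigma\xi_i)$, and
\begin{equation}\label{M}
(\mathcal M\psi)(y)=(2\pi)^{-d/2}\int_{\mathbb R^d}\theta(\xi)\,e^{i\xi\cdot(y-\hat y)}\psi\,d\xi .
\end{equation}
By Plancherel's theorem, $\mathcal M:\mathcal H\to L^2(\mathbb R^d;\mathcal H)$ is an isometry. Let $\nu_\psi$ be the image of the probability measure $\norm{\mathcal M\psi(y)}^2dy$ under a measurable nearest point projection $\pi:\mathbb R^d\to\mathcal P$.

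Given a solution of \eqref{HL}, define
\[
\mathcal E_t(y)=\eps^{-2}\|U-e^{-i\eps\vA_t}\|^2+\|E-\vE_t\|^2+\|B-\vF_t\|^2+\eps^{-2}\norm{\gamma-\Op_U(n+\eps u_t)}_{\HS}^2
\]
and
\[
\Xi(t)=\int_{\mathcal P}\min_q\mathcal E_t(q\cdot y)\,d\nu_{\psi_t}(y).
\]
Thus $\Xi$ is a mean square distance, modulo gauge, for the potential, the fields and the quark response $u$. Finally, let $S=1+\sum_{x,j}|\hat E_j(x)|^2$.

\begin{theorem}\label{thm}
There is a universal number $K$ with the following property. Let Assumption~\ref{ass} hold, let $\mu$ be given by \eqref{mu}, and let $(\vA,\vE,\vW)$ be a solution as in Proposition~\ref{prop:gwp}. Let $T>0$, let $\eps$ be sufficiently small, and let $N\ge\eps^{-K}$. Then, for every smooth normalized $\psi_0\in\mathcal H$ with $\norm{S\psi_0}\le\eps^{-4}$, the solution of \eqref{Schr} satisfies
\begin{equation}
\sup_{0\le t\le T}\Xi(t)\le C\big(\Xi(0)+\eps^2\big).
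\end{equation}
\end{theorem}

The condition on $S$ is mild, since fields of order one have $S\sim\eps^{-3}$. The next result shows that the theorem applies to physical states.

\begin{proposition}\label{prop:states}
In the setting of Theorem~\ref{thm}, assume that $0<n_\pm<1$. Then there is a smooth normalized physical state $\psi_0$ with $\norm{S\psi_0}\le\eps^{-4}$ and $\Xi(0)\le C\eps^2$.
\end{proposition}

The conclusion can be expressed without the measurement \eqref{M}. Let $\mathcal L$ be a closed lattice path starting at the origin, of length at most $\ell$, that is, with at most $\ell/\eps$ steps. Let $U_{\mathcal L}(x)$ be the product of the link variables along $x+\mathcal L$. For $\phi:\mathbb L\to[-1,1]$ and $Z\in\{1,E_j,B_{ij},\rho\}$, consider the Wilson loop with insertion
\[
O=\eps^3\sum_x\phi(x)\tr\big(U_{\mathcal L}(x)Z(x)\big).
\]
Let $\hat O$ be the corresponding operator. Let $O^{\rm cl}_t$ be the same sum formed with the holonomy of $\vA_t$ and with $1$, $\vE_j$, $\vF_{ij}$ or $\vr$.

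\begin{corollary}\label{cor}
In the setting of Theorem~\ref{thm},
\[
\sup_{0\le t\le T}\big\|(\hat O-O_t^{\rm cl})\psi_t\big\|\le C_\ell\big(\Xi(0)^{1/2}+\eps\big).
\]
For the physical states of Proposition~\ref{prop:states} the right-hand side is $O(\eps)$.
\end{corollary}

\begin{remark}
The number of flavours has to diverge, at a polynomial rate that we do not optimize. Large $N$ is a standard controlled limit of hot gauge theory \cite{Moore}, and here it serves as the mean-field parameter. The case of fixed $N$, in which thermal gluons are expected to contribute to $\mu$ at the same order as the quarks, is not covered.
\end{remark}

\begin{remark}
The only trace of the lattice in \eqref{HL} is the dispersion relation in \eqref{mu}. Appendix~\ref{app} removes it by a further limit.
\end{remark}

\subsection{Comparison with the literature}

In the abelian results \cite{LS,L} the charges keep a fixed extension, and the limiting equation is regularized accordingly. Without regularization, fluid equations have been derived for monokinetic data from classical Klein--Gordon or Schr\"odinger fields coupled to Maxwell's equations \cite{Salvi,BenPorat}. Relativistic Vlasov equations have been derived from the Dirac equation in a prescribed field \cite{GLMMS}.

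The non-abelian problem has a different scaling. In the abelian Vlasov limit the potential shifts the momenta by an amount of order one, which in our units means $\vA\sim\eps^{-1}$. In a non-abelian theory the commutator in $\vF$ rules this out for general fields. The field is then driven by an $O(\eps)$ correction to the quark distribution, and the quark dynamics must be controlled up to errors $O(\eps^2)$.

Gauge covariant Wigner operators were introduced into QCD in \cite{EGV}. Equations of the type \eqref{MF} are used for real-time simulations; see \cite{AS}. The Cauchy problem for a different Yang--Mills--Vlasov system, with classical colour charges, is studied in \cite{CBN}. We know of no earlier rigorous derivation of the hard loop equations, either from a quantum gauge theory or from the mean-field equations \eqref{MF}. Nor do we know an earlier proof of Proposition~\ref{prop:gwp}.

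\subsection{Strategy of the proof}

As in \cite{BPSS,LS}, we quantize the classical solution and apply Gr\"onwall's lemma to the difference. The main point is that the quantization $\Op_U$ uses the actual link variables, however rough they are. All terms of order $1/\eps$ are then skew-symmetric or cancel. The result is a linear differential inequality that holds at \emph{every} point of $\mathcal P$, with a constant independent of $\eps$ (Lemma~\ref{lem:stab}). No gauge fixing, small field condition or regularity of $U$ is needed.

To transfer this inequality to the quantum theory, we show that $\nu_{\psi_t}$ solves the Liouville equation of \eqref{MF} approximately (Lemma~\ref{lem:liou}). This is a quantitative relative of the Wigner measure method \cite{AN}, based on a joint measurement in the manner of Arthurs and Kelly \cite{AK}. The error is polynomial in the dimension and involves only first derivatives of the test function. We may therefore test with a minimum over the gauge group, which is how Gauss's law is accommodated.

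The physical states are built by using a vanishing fraction of the flavours as a quantum reference frame, an idea familiar from the theory of superselection rules \cite{KMP}. Proposition~\ref{prop:gwp} extends the light cone argument of Eardley and Moncrief \cite{EM}, in the covariant form of Klainerman and Rodnianski \cite{KR}. The new difficulty there comes from particles that move tangentially to the cone.

\section{Preliminaries}\label{sec:prel}

Throughout, $N\ge\eps^{-K}$. The number $K$ is chosen at the end, so large that each of the finitely many errors $\preceq N^{-c}$ that occur is $\lesssim\eps^2$.

Call a function $O$ on $\mathcal P$ \emph{admissible} if $O=c_0(U)+\sum_ic_i(U)y_i$, where $i$ runs over the coordinates of $E$ and $\gamma$, and the coefficients have supremum and Lipschitz norms $\preceq1$. Its quantization is $\hat O=c_0(\hat U)+\sum_ic_i(\hat U)\hat y_i$.

\begin{lemma}\label{lem:meas}
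Let $\psi$ be smooth and normalized with $\norm{S\psi}\preceq1$, and let $\Psi=\mathcal M\psi$. Then
\begin{subequations}
\begin{align}
\|\hat y_i\Psi\|+\|\hat y_i\hat y_j\Psi\|+\|\langle y\rangle^2\Psi\|&\preceq1,\label{m1}\\
\|(y_i-\hat y_i)\Psi\|+\|\hat y_i\Psi-\mathcal M\hat y_i\psi\|+\|\operatorname{dist}(y,\mathcal P)\Psi\|&\preceq\sigma,\label{m2}\\
\|(\hat O-O(\pi y))\Psi\|+\|\hat O\Psi-\mathcal M\hat O\psi\|&\preceq\sigma^{1/2}\quad\text{for admissible }O.\label{m3}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
The operators $\hat y_i$ span a Lie algebra: $[\hat E,\hat E]$, $[\hat E,\hat U]$ and $[\hat\gamma,\hat\gamma]$ are $1/N$ times linear functions of $\hat E$, $\hat U$ and $\hat\gamma$ respectively, and all other commutators vanish. Therefore
\begin{equation}\label{Ad}
e^{-i\xi\cdot\hat y}\,\hat y\,e^{i\xi\cdot\hat y}=e^{J(\xi)/N}\hat y ,
\end{equation}
where the matrix $J(\xi)$ is linear in $\xi$. On the support of $\theta$ we have $\norm{J(\xi)}/N\preceq(\sigma N)^{-1}\le\sigma$.

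The Fourier transform of $\Psi$ is $\widetilde\Psi(\xi)=\theta(\xi)e^{-i\xi\cdot\hat y}\psi$, and $y_i$ acts on it as $i\partial_{\xi_i}$. By Duhamel's formula,
\[
y_i\widetilde\Psi=i(\partial_i\theta)\,e^{-i\xi\cdot\hat y}\psi+\int_0^1\big(e^{sJ(\xi)/N}\hat y\big)_i\,ds\;\widetilde\Psi .
\]
The first and second derivatives of $\theta$ have $L^2$ norms $\lesssim\sigma$. The operators $\hat U$ and $\hat\gamma$ are bounded, and $S$ commutes with $\hat E$, so $\|\hat y_i\psi\|+\|\hat y_i\hat y_j\psi\|\preceq1$. Differentiating once more and using \eqref{Ad} to move the $\hat y_i$ onto $\psi$, we obtain \eqref{m1} and the first two bounds in \eqref{m2}. The third follows from $\operatorname{dist}(y,\mathcal P)\le|y_U-\hat U|$, an inequality between multiplication operators. Here $y_U$ denotes the $U$-coordinates of $y$.

For \eqref{m3}, write
\[
\big(c_i(\hat U)\hat y_i-c_i(\pi y)y_i\big)\Psi=c_i(\hat U)(\hat y_i-y_i)\Psi+y_i\big(c_i(\hat U)-c_i(\pi y)\big)\Psi .
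\]
We have $|c_i(\hat U)-c_i(\pi y)|\preceq w:=\min\{1,|\hat U-y_U|\}$, and $\|\langle y\rangle w\Psi\|^2\le\|\langle y\rangle^2\Psi\|\,\|w\Psi\|\preceq\sigma$. This gives the first bound. The second follows from \eqref{Ad}, which moves the commuting family $\hat U$ by a distance $\preceq\sigma$ within $\mathcal U$.
\end{proof}

\begin{lemma}\label{lem:liou}
Let $\psi_t$ be as in Theorem~\ref{thm}. Let $\Phi\ge0$ be locally Lipschitz on $[0,T]\times\mathcal P$, with
\[
\Phi\preceq\langle y\rangle^2,\qquad|\partial_t\Phi|+|\nabla\Phi|\preceq\langle y\rangle,\qquad(\partial_t+\mathcal V)\Phi\le C\Phi\quad\text{a.e.}
\]
Then, for $t\le T$,
\[
\int\Phi_t\,d\nu_{\psi_t}-e^{Ct}\int\Phi_0\,d\nu_{\psi_0}\preceq\sigma^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{H2}, the operator $2\kappa H/(N\eps^2)-S$ has norm $\preceq1$. Since $\norm{H\psi_t}$ is conserved, $\norm{S\psi_t}\preceq1$, and Lemma~\ref{lem:meas} applies to $\Psi_t=\mathcal M\psi_t$.

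The operator $H/N$ is a polynomial of bounded degree in $\hat y$, with coefficients $\preceq1$, and $\hat E$ enters it only through $\|\hat E\|^2$. Inserting \eqref{Ad} and expanding to second order gives
\[
e^{-i\xi\cdot\hat y}He^{i\xi\cdot\hat y}=H+\eps\,\xi\cdot\hat{\mathcal V}+\mathcal R(\xi),\qquad\hat{\mathcal V}_i:=\tfrac i\eps[H,\hat y_i],
\]
with $\|\mathcal R\widetilde\Psi_t\|\preceq N(\sigma N)^{-2}=\sigma$ by \eqref{m1}. Consequently
\begin{equation}\label{Psi}
\partial_t\Psi_t=-\tfrac i\eps H\Psi_t-\hat{\mathcal V}\cdot\nabla_y\Psi_t+r_t,\qquad\norm{r_t}\preceq\sigma .
\end{equation}
By \eqref{MF}, each $\hat{\mathcal V}_i$ is the quantization of the admissible function $\mathcal V_i$, up to an operator of norm $\preceq1/N$.

The map $\pi$ acts link by link. It is therefore a smooth submersion on $\{\operatorname{dist}(y,\mathcal P)<2c\}$, with $c>0$ depending only on $G$. Let $\chi$ be a smooth function of $\operatorname{dist}(y,\mathcal P)$ with values in $[0,1]$, equal to $1$ for distances below $c/2$ and to $0$ for distances above $c$. Put $\widetilde\Phi=\chi\cdot(\Phi\circ\pi)$. By \eqref{m1} and \eqref{m2},
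\[
\Big|\int\Phi_t\,d\nu_{\psi_t}-\langle\Psi_t,\widetilde\Phi_t\Psi_t\rangle\Big|\preceq\sigma .
\]
The symmetric operators $H$ and $\hat{\mathcal V}_i$ commute with functions of $y$, and $\widetilde\Phi+|\nabla\widetilde\Phi|\preceq\langle y\rangle^2$. So \eqref{Psi}, an integration by parts in $y$, and \eqref{m3} give
\[
\Big|\frac d{dt}\langle\Psi_t,\widetilde\Phi_t\Psi_t\rangle-\big\langle\Psi_t,\big(\partial_t\widetilde\Phi+\mathcal V(\pi y)\cdot\nabla\widetilde\Phi\big)\Psi_t\big\rangle\Big|\preceq\sigma^{1/2}.
\]
The vector $\mathcal V(\pi y)$ is tangent to $\mathcal P$ at $\pi y$. It is thus orthogonal to $\nabla\chi(y)$, and
\[
|d\pi(y)\mathcal V(\pi y)-\mathcal V(\pi y)|\preceq\langle y\rangle\operatorname{dist}(y,\mathcal P).
\]
Preimages of null sets under a submersion are null. Hence, almost everywhere,
\[
\partial_t\widetilde\Phi+\mathcal V(\pi y)\cdot\nabla\widetilde\Phi-C\widetilde\Phi\preceq\langle y\rangle^2\operatorname{dist}(y,\mathcal P).
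\]
The expectation of the right-hand side is $\preceq\sigma$. Gr\"onwall's lemma finishes the proof.
\end{proof}

Next we discretize the classical fields. Set $U^c_j=e^{-i\eps\vA_j}$, define $E^c$ by $\partial_tU^c=i\eps E^cU^c$, and let $B^c$ be the magnetic field of $U^c$. These functions are defined for all $x\in\mathbb T$, and Taylor's formula gives
\begin{equation}\label{disc}
E^c=\vE+O(\eps),\qquad B^c=\vF+O(\eps)\qquad\text{in }C^1([0,T]\times\mathbb T).
\end{equation}
For an arbitrary point $(U,E,\gamma)\in\mathcal P$ we put
\[
a=\eps^{-1}(U-U^c),\qquad e=E-E^c,\qquad b=B-B^c,\qquad\eta=\eps+\norm a+\norm e+\norm b .
\]

\begin{lemma}\label{lem:hol}
Let $m,k\in\mathbb Z^3$ with $|k|\le1$, and let $f$ be a smooth matrix-valued function on $\mathbb T$. Then
\begin{subequations}
\begin{align}
\delta_E\tau^m&=i\eps\,(m\cdot\vE+r_m)\,\tau^m,\label{h1}\\
\tau^k\tau^m&=\Big(1-i\eps^2\sum_{i>j}k_im_j\vF_{ij}+\eps^2r_{k,m}\Big)\tau^{k+m},\label{h2}\\
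\tau^kf(\tau^k)^*&=f+\eps\,k\cdot Df+\eps r,\label{h3}
\end{align}
\end{subequations}
and \eqref{h2} also holds with $k$ and $m$ interchanged. The remainders are multiplication operators with $\norm{r_m}+\norm{r_{k,m}}\lesssim\langle m\rangle^2\eta$ and $\norm r\lesssim\norm f_{C^2}\eta$.
\end{lemma}

\begin{proof}
The link variables are unitary. By telescoping, their product $V$ along a path of $l$ steps satisfies
\begin{equation}\label{tel}
|V-1|\lesssim\eps l+\eps\textstyle\sum_{\rm path}|a| .
\end{equation}
The operator $(i\eps)^{-1}(\delta_E\tau^m)(\tau^m)^*$ is the signed sum of $VEV^*$ over the links of the path that defines $\tau^m$. Insert $E=E^c+e$ and use \eqref{disc} and \eqref{tel}. This gives \eqref{h1}.

To bring $\tau^k\tau^m$ into the standard order, one exchanges two neighbouring factors $O(|m|)$ times, using $\tau_i\tau_j=U_{ij}\tau_j\tau_i$. Each exchange produces a unitary factor $VU_{ij}(x')^{\pm1}V^*$, where $|x'-x|\lesssim\eps\langle m\rangle$ and $V$ is as above with $l\lesssim\langle m\rangle$. Since $U_{ij}=1-i\eps^2(B^c_{ij}+b_{ij})$, this factor differs from $\exp(\mp i\eps^2\vF_{ij}(x))$ by at most
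\[
C\eps^2\Big(|b(x')|+\eps\langle m\rangle+\eps\textstyle\sum_{\rm path}|a|\Big).
\]
Telescoping the product of these unitaries gives \eqref{h2}.

Finally, \eqref{h3} is Taylor's formula if $U=U^c$. Replacing $U^c$ by $U$ costs $C\eps|a|\,\norm f_\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

\subsection{Quantization of the hard loop equations}

Define the force symbol
\[
\mathfrak f=\vE\cdot\nabla_pn-\sum_{i>j}\vF_{ij}\big(\partial_ih\,\partial_jn-\partial_in\,\partial_jh\big),
\]
where $\partial_i=\partial_{p_i}$. We compute its diagonal part with respect to $P_\pm$. Let $P=P_s$. Then $h=s\lambda(2P-1)$, and $\partial_iP$ is off-diagonal. The diagonal part of $\partial_ih\,\partial_j(n_sP)$ is therefore
\[
s\,v_i\,\partial_jn_s\,P+2s\lambda n_s\,\partial_iP\,\partial_jP,
\]
and that of $\partial_i(n_sP)\,\partial_jh$ is
\[
s\,v_j\,\partial_in_s\,P+2s\lambda n_s\,\partial_iP\,\partial_jP .
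\]
The terms with $\partial_iP\,\partial_jP$ cancel in the difference. Hence the diagonal part of $\mathfrak f$ is $\sum_s(\vE+sv\times\vB)\cdot\nabla n_s\,P_s$.

Also $P_s\nabla_ph\,P_s=svP_s$. By \eqref{u} and the third equation of \eqref{HL}, the symbol
\[
z=\partial_tu+\nabla_ph\cdot Du+\mathfrak f
\]
is off-diagonal. We set $u'=-\sum_s(2is\lambda)^{-1}P_szP_{-s}$, so that
\begin{equation}\label{corr}
[h,n]=[h,u]=0,\qquad i[h,u']+z=0 .
\end{equation}
The approximate quark density matrix is
\[
\tilde\gamma=\Op_U(n+\eps w),\qquad w=u+\eps u' .
\]
It is a function of $t$ and $U$. The Fourier coefficients $n_m$ and $w_m$, together with their derivatives in $(t,x)$, decay faster than any power of $m$, uniformly in $\eps$.

\begin{lemma}\label{lem:res}
At every point of $[0,T]\times\mathcal P$, and for every $\mathfrak g$-valued link field $X$,
\begin{align}
\big\|(\partial_t+\delta_E)\tilde\gamma+\tfrac i\eps[h_U,\tilde\gamma]\big\|_{\HS}&\lesssim\eps\eta,\label{r1}\\
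\big|\kappa\eps\Tr(\tilde\gamma\,\delta_Xh_U)-\langle X,\vj\rangle\big|&\lesssim\eta\norm X.\label{r2}
\end{align}
\end{lemma}

\begin{proof}
Write $h=\sum_{|k|\le1}h_ke^{ik\cdot p}$, and let $\equiv$ denote equality up to an operator with $\norm\cdot_{\HS}\lesssim\eps\eta$. By \eqref{h1},
\[
(\partial_t+\delta_E)\tilde\gamma\equiv\eps\Op_U\big(\partial_tu+\vE\cdot\nabla_pn\big).
\]
The matrices $h_k$ and $n_m$ are constant and act only on the spin. So \eqref{h2} and $[h,n]=0$ give
\begin{align*}
\tfrac i\eps[h_U,\Op_U(n)]&\equiv\eps\sum_{k,m}\sum_{i>j}\vF_{ij}\big(k_im_j\,h_kn_m-m_ik_j\,n_mh_k\big)\tau^{k+m}\\
&=\eps\Op_U\big(\mathfrak f-\vE\cdot\nabla_pn\big).
\end{align*}
By \eqref{h3} and \eqref{h2},
\begin{align*}
i[h_U,\Op_U(w)]&=i\sum_{k,m}\Big(h_k\big(\tau^kw_m(\tau^k)^*\big)\tau^k\tau^m-w_mh_k\,\tau^m\tau^k\Big)\\
&\equiv\Op_U\big(i[h,w]+\eps\nabla_ph\cdot Du\big).
\end{align*}
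The three right-hand sides add up to zero by \eqref{corr}. This proves \eqref{r1}.

For \eqref{r2} we use
\begin{equation}\label{dh}
\delta_Xh_U=i\eps\sum_j\big(h_{e_j}X_j\tau_j-h_{-e_j}\tau_j^*X_j\big).
\end{equation}
Only closed paths contribute to the trace. Those that wind around the torus require $|m|\ge\eps^{-1}-1$, and their contribution is $\lesssim\eps\norm X$. The others have $m=\mp e_j$. In these terms $n$ drops out, because $\tr X_j=0$. What remains is
\[
i\kappa\eps^3\sum_{x,j}\tr\Big(X_j\big(h_{e_j}\tau_jw_{-e_j}\tau_j^*-h_{-e_j}w_{e_j}\big)\Big)(x).
\]
By \eqref{h3} this equals
\[
\kappa\eps^3\sum_{x,j}\int\tr\big(X_j\,\partial_jh\,u\big)\frac{dp}{(2\pi)^3}+O(\eta\norm X).
\]
Since $\tr_{\mathbb C^4}(\partial_jh\,P_s)=2sv_j$, formulas \eqref{u} and \eqref{mu} identify the main term as $\langle X,\vj\rangle$.
\end{proof}

\subsection{Gr\"onwall estimate}

Define
\[
\mathcal G_t(y)=\eps^2+\norm a^2+\norm e^2+\norm b^2+\eps^{-2}\norm{\gamma-\tilde\gamma}_{\HS}^2 .
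\]
By \eqref{disc} and the definition of $w$,
\begin{equation}\label{equiv}
\mathcal G_t\lesssim\mathcal E_t+\eps^2\lesssim\mathcal G_t .
\end{equation}

\begin{lemma}\label{lem:stab}
The inequality $(\partial_t+\mathcal V)\mathcal G\le C\mathcal G$ holds on all of $[0,T]\times\mathcal P$.
\end{lemma}

\begin{proof}
A dot denotes $\partial_t+\mathcal V$. Note that $\eta\lesssim\mathcal G^{1/2}$.

\emph{Quarks.} The commutator with $h_U$ is skew-symmetric for the Hilbert--Schmidt product. Thus \eqref{MF} and \eqref{r1} give
\[
\big(\eps^{-2}\norm{\gamma-\tilde\gamma}_{\HS}^2\big)^{\textstyle\cdot}\lesssim\eps^{-1}\norm{\gamma-\tilde\gamma}_{\HS}\,\eta\lesssim\mathcal G .
\]

\emph{Potential.} We have $\dot a=ieU+i\eps E^ca$, so $\norm{\dot a}\lesssim\eta$.

\emph{Fields.} By \eqref{curl}, $\eps\,\mathcal C_UX$ is a sum of four products, each consisting of link variables and one factor $X$. Telescoping gives, on each plaquette,
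\begin{equation}\label{CC}
|(\mathcal C_U-\mathcal C_{U^c})X|\lesssim\Big(\sum|a|\Big)\Big(\sum|X|\Big),
\end{equation}
where both sums run over the four links of the plaquette. Since $E^c$ is bounded,
\begin{equation}\label{bdot}
\dot b=-\mathcal C_Ue-(\mathcal C_U-\mathcal C_{U^c})E^c,\qquad\norm{(\mathcal C_U-\mathcal C_{U^c})E^c}\lesssim\norm a .
\end{equation}
For the electric field, \eqref{MF} gives
\begin{align*}
\langle X,\dot e\rangle=\langle\mathcal C_UX,b\rangle&+\big\langle(\mathcal C_U-\mathcal C_{U^c})X,B^c\big\rangle\\
&+\big[\langle\mathcal C_{U^c}X,B^c\rangle-\langle X,\vj+\partial_tE^c\rangle\big]\\
&-\big[\kappa\eps\Tr(\gamma\,\delta_Xh_U)-\langle X,\vj\rangle\big].
\end{align*}
The second term is $\lesssim\norm a\norm X$, by \eqref{CC}.

In the third term we use $U^c_{ij}=1+O(\eps^2)$ in \eqref{curl} and sum by parts. With \eqref{disc} this gives $\langle\mathcal C_{U^c}X,B^c\rangle=\langle X,D\times\vB\rangle+O(\eps\norm X)$. So the third term is $O(\eps\norm X)$, by the second equation of \eqref{HL}.

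By \eqref{dh}, $\norm{\delta_Xh_U}_{\HS}\lesssim\eps\norm X$, and hence
\[
\eps\,\big|\Tr\big((\gamma-\tilde\gamma)\delta_Xh_U\big)\big|\lesssim\eps^{-1}\norm{\gamma-\tilde\gamma}_{\HS}\norm X .
\]
Together with \eqref{r2}, this bounds the fourth term by $C\mathcal G^{1/2}\norm X$.

Now take $X=e$. The term $\langle\mathcal C_Ue,b\rangle$ cancels the contribution of the first term in \eqref{bdot}, and we obtain $\langle e,\dot e\rangle+\langle b,\dot b\rangle\lesssim\mathcal G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $\Phi_t(y)=\min_q\mathcal G_t(q\cdot y)$. The function $\mathcal G^{1/2}$ is Lipschitz in $(t,y)$ with a constant $\preceq1$, and gauge transformations are isometries. So $\Phi$ satisfies the growth conditions of Lemma~\ref{lem:liou}.

At a point where $\Phi$ is differentiable, its derivative is that of $\mathcal G_t(q\cdot y)$ for any minimizing $q$. Since $\mathcal V$ is gauge equivariant, Lemma~\ref{lem:stab} gives $(\partial_t+\mathcal V)\Phi\le C\Phi$ almost everywhere. The theorem follows from Lemma~\ref{lem:liou} and \eqref{equiv}.
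\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The function $O$ is admissible. By \eqref{m3},
\[
\big\|(\hat O-O_t^{\rm cl})\psi_t\big\|\le\Big(\int|O-O^{\rm cl}_t|^2\,d\nu_{\psi_t}\Big)^{1/2}+C_\ell\,\eps .
\]
Telescoping along the loop shows that the $L^2$ distance between $U_{\mathcal L}$ and the classical holonomy is at most $C\ell(\norm a+\eps)$. Each insertion $Z$ is within $C(\mathcal E_t^{1/2}+\eps)$ of its classical counterpart in $L^2$, and the latter is bounded. For $Z=\rho$ this uses the fact that the diagonal of $\Op_U(n+\eps u)$ is the $p$-average of the symbol, up to winding terms that are $O(\eps^2)$.

Hence $|O(y)-O_t^{\rm cl}|\le C_\ell(\mathcal E_t(y)^{1/2}+\eps)$. As $O$ is gauge invariant, we may minimize the right-hand side over the orbit of $y$. Now apply Theorem~\ref{thm}.
\end{proof}

\section{Construction of physical states}\label{sec:states}

In this section we prove Proposition~\ref{prop:states}. All classical fields are taken at $t=0$. The generator of gauge transformations at the site $x$ is, up to sign, $N\hat Q(x)$, where
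\[
Q(x)=\kappa^{-1}\sum_j\big(E_j-\tau_j^*E_j\tau_j\big)(x)-\Pi\tr_{\mathbb C^4}\gamma(x,x).
\]

\paragraph{A classical point with $Q=0$.}
Let $U=U^c$, and choose $c>0$ with $2c\le n_\pm\le1-2c$. All plaquettes are $1+O(\eps^2)$. So, in operator norm,
\[
\Op_U(f)^*=\Op_U(f)+O(\eps^2),\qquad\Op_U(f)^*\Op_U(f)=\Op_U(f^2)+O(\eps^2)
\]
for every smooth Hermitian $f(p)$ that acts only on the spin. Similarly $\Op_U(u)^*=\Op_U(u)+O(\eps)$.

Let $\gamma'$ be the self-adjoint part of $\Op_U(n+\eps u)$. It differs from $\Op_U(n+\eps u)$ by $O(\eps^2)$. Taking $f=(n-c)^{1/2}$ and $f=(1-c-n)^{1/2}$, we find $c/2\le\gamma'\le1-c/2$ for small $\eps$.

At the point $(U^c,\vE,\gamma')$ we have $Q=\eps\kappa^{-1}(D\cdot\vE-\vr)+O(\eps^2)=O(\eps^2)$, by \eqref{Gauss}. Let $\gamma^0$ be the sum of $\gamma'$ and the multiplication operator $Q(x)/4$. Then $y^0=(U^c,\vE,\gamma^0)$ satisfies
\[
Q=0,\qquad c/4\le\gamma^0\le1-c/4,\qquad\mathcal E_0(y^0)\lesssim\eps^2 .
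\]

\paragraph{A state localized at $y^0$.}
Set aside $N_2=\lceil C_1N^{3/5}\rceil$ flavours, where $C_1$ is a large constant. Let $\mathcal H'$ be the Hilbert space of the gauge field and the other $N-N_2$ flavours. Let $\hat y'$ and $\hat Q'$ be the variables obtained by omitting the $N_2$ flavours from $\hat\gamma$, keeping the factor $1/N$.

Let $\gamma^0$ have eigenvalues $\gamma_i$ and eigenvectors $f_i$. Put the $r$-th flavour in the Slater determinant of those $f_i$ for which $r\le N\gamma_i$. On each link take the wave packet
\[
e^{iY}U_j^c(x)\mapsto\mathrm{const}\cdot\chi(N^{1/2}Y)\,e^{iN\tr(\vE_j(x)Y)/\kappa},\qquad Y\in\mathfrak g,
\]
with a fixed $0\ne\chi\in C_c^\infty(\mathfrak g)$. The flavours are independent. So the normalized product state $\varphi\in\mathcal H'$ satisfies
\[
\|(\hat y_i'-y_i^0)\varphi\|\lesssim N^{-1/2},\qquad\norm{S\varphi}\lesssim\eps^{-3}.
\]
Since $Q(y^0)=0$, it follows that $\|N\hat Q'(x)\varphi\|\lesssim N^{1/2}$.

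Project $\varphi$ onto the subspace on which all the commuting Casimir operators $N^2|\hat Q'(x)|^2$ are at most $N^{6/5}$, and normalize. Call the result $\varphi'$. It is smooth, and $\norm{\varphi-\varphi'}\preceq N^{-1/10}$ by Chebyshev's inequality. The projection commutes with $S$, so $\norm{S\varphi'}\lesssim\eps^{-3}$. By interpolation,
\begin{equation}\label{loc}
\|(\hat y_i'-y_i^0)\varphi'\|\preceq N^{-1/20}.
\end{equation}

\paragraph{The reference frame.}
Let $\mathcal K\subset L^2(G)$ be spanned by the matrix coefficients of the irreducible representations with Casimir at most $N^{6/5}$. Under left translations, each such representation $V$ occurs in $\mathcal K$ with multiplicity $\dim V$.

We claim that $\mathcal K$ embeds equivariantly into the Fock space $(\Lambda\mathbb C^{N_c})^{\otimes4N_2}$ of the $N_2$ flavours at one site. The highest weight of $V$ is a sum of $k\lesssim N^{3/5}$ fundamental weights. Therefore $V$ occurs in $(\Lambda\mathbb C^{N_c})^{\otimes k}$, and $\dim V\le2^{N_ck}$. Each of the other $4N_2-k$ factors contains two copies of the trivial representation. So $V$ has multiplicity at least $2^{4N_2-k}$, which exceeds $\dim V$ if $C_1$ is large. This proves the claim.

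The function $q\mapsto R(q)\varphi'$ on $G^{\mathbb L}$ is a unit vector in $\mathcal H'\otimes\mathcal K^{\otimes\mathbb L}$. It is invariant under the combined action of $R$ and of left translations. The embedding turns it into a physical state $\psi_0\in\mathcal H$, with reduced density matrix
\begin{equation}\label{red}
\int R(q)|\varphi'\rangle\langle\varphi'|R(q)^*\,dq
\end{equation}
on $\mathcal H'$. In particular $\norm{S\psi_0}=\norm{S\varphi'}\le\eps^{-4}$ for small $\eps$.

\paragraph{The estimate of $\Xi(0)$.}
Define $\mathcal M'$ by \eqref{M} with $\hat y'$ in place of $\hat y$. Lemma~\ref{lem:meas} applies to it as well. The operator $\xi\cdot(\hat y-\hat y')$ commutes with $\xi\cdot\hat y'$, and on the support of $\theta$ its norm is $\preceq N_2/(\sigma N)\lesssim N^{-1/15}$. Hence $\norm{\mathcal M\psi_0-\mathcal M'\psi_0}\preceq N^{-1/15}$. By \eqref{m1}, replacing $\mathcal M$ by $\mathcal M'$ changes $\Xi(0)$ by $\preceq N^{-1/15}$.

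By \eqref{red}, $\norm{\mathcal M'\psi_0(y)}^2$ is the average over $q$ of $\norm{\mathcal M'R(q)\varphi'(y)}^2$. Gauge transformations act orthogonally on the coordinates. So \eqref{loc} and \eqref{m2} give
\[
\big\|\,|y-q\cdot y^0|\,\mathcal M'R(q)\varphi'\big\|\preceq N^{-1/20}.
\]
Finally, $\mathcal E_0^{1/2}$ has Lipschitz constant $\preceq1$, and therefore
\[
\mathcal E_0(q^{-1}\cdot\pi y)-2\mathcal E_0(y^0)\preceq|y-q\cdot y^0|^2 .
\]
Altogether $\Xi(0)\lesssim\eps^2$. \qed

\section{Solution theory of the hard loop equations}\label{sec:gwp}

In this section we prove Proposition~\ref{prop:gwp}. Norms are continuum norms, and constants depend on $T$, $\mu$ and the data.

\subsection{Local solutions}\label{sec:local}

Treat $\vB$ as an additional unknown, with $\partial_t\vB=-D\times\vE$. For $s\ge2$, consider $(\vA,\vE,\vB,\vW)$ in
\[
\mathcal X_s=H^s(\mathbb T)\times C\big(\{|v|\le2\};H^s(\mathbb T)\big).
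\]
The free Maxwell and transport equations generate a strongly continuous group of isometries on $\mathcal X_s$. The other terms are bounded linear maps and products. Picard iteration and the tame product estimate give a unique local solution, smooth in $(t,x)$, which continues as long as its supremum norm stays bounded. Smoothness in $v$ follows from the linear equation for $\vW$.

The relation between $\vA$ and $\vB$ is preserved. So is \eqref{Gauss}, because both of its sides have time derivative $-D\cdot\vj$; for the right-hand side this uses \eqref{adm}.

Write $F=(\vE,\vB)$ and
\[
M(t)=\norm{F(t)}_\infty,\qquad Z(t)=3+\int_0^tM(s)^2\,ds .
\]
Integrating along characteristics gives $\norm{\vA}_\infty+\norm{\vW}_\infty\lesssim Z^{1/2}$. It therefore suffices to bound $M$ on bounded time intervals. We will prove
\begin{equation}\label{goal}
M^2\lesssim Z\log Z .
\end{equation}
This means $Z'\lesssim Z\log Z$, which gives the required bound.

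\subsection{Global solutions}

\paragraph{Energy estimates.}
Let $Y_k=\|D^kF\|_2+\sup_v\|D^k\vW\|_2$. The principal part of the system is skew-symmetric, and commutators of covariant derivatives are bounded by $|F|$. Hence
\[
Y_0'\lesssim Y_0,\qquad Y_1'\lesssim Y_1+MY_0,\qquad Y_2'\lesssim Y_2+(M+\norm\vW_\infty)Y_1 .
\]
It follows that
\begin{equation}\label{Y}
Y_0\lesssim1,\qquad Y_1\lesssim Z^{1/2},\qquad Y_2\lesssim Z .
\end{equation}
Put $\Box=\partial_t^2-D\cdot D$ and $[X\times Y]_i=\sum_{j,k}\epsilon_{ijk}[X_j,Y_k]$. Differentiating Maxwell's equations gives
\begin{equation}\label{wave}
\Box\vE=2i[\vE\times\vB]-D\vr-\partial_t\vj,\qquad\Box\vB=i[\vB\times\vB]-i[\vE\times\vE]+D\times\vj .
\end{equation}
By the equation for $\vW$, the terms containing $\vr$ and $\vj$ are bounded by $C|F|+C\int|D\vW|\,d|\mu|$.

\paragraph{Flux estimates.}
Extend the solution periodically. Fix a vertex $(t_0,x_0)$, and from now on let $Z=Z(t_0)$. Consider the backward cone
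\[
\mathcal N=\{(t_0-r,\,x_0+r\omega):0\le r\le t_0,\ \omega\in S^2\}
\]
with the measure $r^2dr\,d\omega$. Let $D^\perp$ be the covariant gradient tangential to the spheres, and let
\[
F^\sharp=\big(\omega\cdot\vE,\ \omega\cdot\vB,\ \vE-(\omega\cdot\vE)\omega-\omega\times\vB\big).
\]
The flux of Maxwell energy through $\mathcal N$ is $\frac12\int_{\mathcal N}|F^\sharp|^2$. The flux of the energy of the wave equation \eqref{wave} dominates $\frac12\int_{\mathcal N}|D^\perp F|^2$. The two energy identities and \eqref{Y} give
\begin{align}
\int_{\mathcal N}|F^\sharp|^2&\lesssim1+\int_0^{t_0}\norm\vj_2\norm\vE_2\,dt\lesssim1,\label{fl1}\\
\int_{\mathcal N}|D^\perp F|^2&\lesssim1+\int_0^{t_0}\big(\norm{\Box F}_2+MY_0\big)(1+Y_1)\,dt\lesssim Z .\label{fl2}
\end{align}
If $\omega=e_3$ and $F^\sharp=0$, then $\vE=(-\vB_2,\vB_1,0)$ and $\vB_3=0$, and the quadratic terms in \eqref{wave} vanish. These terms are therefore bounded by $C|F||F^\sharp|$, as observed in \cite{EM}.

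\paragraph{Representation formula.}
Let $D_r=\omega\cdot D$, $D_L=-\partial_t+D_r$ and $D_{\underline L}=-\partial_t-D_r$. For each component $\Phi$ of $F$,
\[
D_LD_{\underline L}(r\Phi)=r\big(\Box\Phi+D^\perp\!\cdot D^\perp\Phi+i[\omega\cdot\vE,\Phi]\big).
\]
Transport a unit vector $\zeta\in\mathfrak g$ from the vertex along the generators, so that $D_L\zeta=0$. Pair the identity with $\zeta$, integrate with respect to $dr\,d\omega$, and integrate by parts on the spheres. The boundary term at $r=0$ is $4\pi\tr(\zeta\Phi(t_0,x_0))$, up to sign, and the one at $r=t_0$ involves only the data. Hence
\begin{equation}\label{Kir}
|F(t_0,x_0)|\lesssim1+\int_{\mathcal N}\frac1r\Big(|F||F^\sharp|+|D^\perp\zeta||D^\perp F|+|F|+\int|D\vW|\,d|\mu|\Big).
\end{equation}
By \eqref{fl1} and the Cauchy--Schwarz inequality, the first and third terms in the integral contribute $\lesssim Z^{1/2}$.

The commutator $[D_L,rD^\perp]$ involves only $rF^\sharp$. Thus $r|D^\perp\zeta|\lesssim\int_0^rs|F^\sharp|\,ds$ along each generator. Hardy's inequality gives
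\[
\|r^{-1}D^\perp\zeta\|_{L^2(\mathcal N)}\lesssim\|F^\sharp\|_{L^2(\mathcal N)}\lesssim1 .
\]
By \eqref{fl2}, the second term also contributes $\lesssim Z^{1/2}$.

\paragraph{The kinetic source.}
Fix $v$, and put $I(x)=\sup_{t\le t_0}|D\vW(t,x+vt,v)|$. Since
\[
|(\partial_t+v\cdot D)D\vW|\lesssim|DF|+|F||\vW|,
\]
we have $\norm I_2\lesssim1+\int_0^{t_0}(Y_1+MY_0)\,dt\lesssim Z^{1/2}$.

The map $r\omega\mapsto x_0+r\omega-v(t_0-r)$ has Jacobian $1+v\cdot\omega$. It is at most two-to-one outside a null set of values, because $r$ solves a quadratic equation. Consequently
\[
\int_{\mathcal N}|1+v\cdot\omega|\,|D\vW|^2\lesssim Z .
\]
Let $\delta=Z^{-2}$. Uniformly in $|v|\le2$, the set $\Omega_\delta=\{\omega:|1+v\cdot\omega|<\delta\}$ has area $\lesssim\delta$, and
\[
\int_{S^2\setminus\Omega_\delta}|1+v\cdot\omega|^{-1}d\omega\lesssim\log(1/\delta).
\]
By the Cauchy--Schwarz inequality, the directions outside $\Omega_\delta$ contribute at most $C(Z\log Z)^{1/2}$ to $\int_{\mathcal N}r^{-1}|D\vW|$.

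For the directions in $\Omega_\delta$ we use the trace theorem on each sphere, together with $|\nabla|D\vW||\le|D^2\vW|$. They contribute at most
\[
C\delta^{1/2}\int_0^{t_0}\Big(\int_{S^2}r^2|D\vW|^2d\omega\Big)^{1/2}dr\lesssim\delta^{1/2}\sup_{t\le t_0}(Y_1+Y_2)\lesssim1 .
\]
Integrating in $v$ and inserting the result in \eqref{Kir} gives \eqref{goal}. \qed

\appendix
\section{The Blaizot--Iancu equations}\label{app}

Solutions of \eqref{HL} depend continuously on $\mu$. Suppose that $\mu_k\to\mu$ weakly and that the data converge in $\mathcal X_2$. Let $\vW$ belong to the solution for $\mu$. The functions $v\mapsto v\otimes\vW(t,\cdot,v)$, $t\le T$, form a compact subset of $C(\{|v|\le2\};H^2)$. Hence $\int v\,(\vW\cdot d(\mu_k-\mu))\to0$ in $H^2$, uniformly in $t\le T$. Duhamel's formula and Gr\"onwall's lemma then give convergence of the solutions in $C([0,T];\mathcal X_2)$.

If $\mu\ne0$, data that satisfy \eqref{Gauss} for $\mu$ can be adjusted to satisfy it for $\mu_k$. Choose a smooth $\mathbb R^3$-valued $f(v)$ with $\int f\cdot d\mu\ne0$, and add to $\vW$ the small term
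\[
f(v)\,\Big(\int f\cdot d\mu_k\Big)^{-1}\int\vW\cdot d(\mu-\mu_k).
\]

Now fix a temperature $\Theta>0$, a chemical potential $\mu_q$ and a coupling $\kappa_0>0$. Let $n_F(x)=(1+e^{(x-\mu_q)/\Theta})^{-1}$. For a large parameter $\Lambda$, which measures the lattice cutoff against the momenta of the quarks, take
\[
n_s(p)=n_F(s\Lambda\lambda(p)),\qquad m_q=\Lambda^{-2},\qquad\kappa=\kappa_0\Lambda^2 .
\]
As $\Lambda\to\infty$, we have $\Lambda\lambda(p/\Lambda)\to|p|$ and $v(p/\Lambda)\to p/|p|$. Moreover, $\lambda(p)\ge2|p|/\pi$ on $[-\pi,\pi]^3$. By dominated convergence, the measures \eqref{mu} converge weakly to $m_D^2\,v\,d\Omega(v)/4\pi$, where
\[
m_D^2=-\frac{\kappa_0}{\pi^2}\int_{\mathbb R}x^2n_F'(x)\,dx=\kappa_0\Big(\frac{\Theta^2}3+\frac{\mu_q^2}{\pi^2}\Big).
\]
In the units of $\mathbb T$, the temperature and the chemical potential are $\Theta_*=\Theta/(\Lambda\eps)$ and $\mu_*=\mu_q/(\Lambda\eps)$. The conventionally normalized coupling is $g_0^2=2g^2$. Thus
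\[
m_D^2=g_0^2N\Big(\frac{\Theta_*^2}6+\frac{\mu_*^2}{2\pi^2}\Big),
\]
which is the quark contribution to the Debye mass \cite{BI02}. By Corollary~\ref{cor}, letting first $\eps\to0$ and then $\Lambda\to\infty$, the Wilson loops in the physical states of Proposition~\ref{prop:states} converge to those of the solution of the Blaizot--Iancu equations, uniformly on bounded time intervals.

\end{document}
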